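\documentclass[a4paper]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumerate}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\slp}{sl}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\HH}{H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\p}{\mathfrak p}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\hG}{\widehat\Gamma}
\newcommand{\bn}{\mathbf n}
\newtheorem*{Main}{Main Theorem}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Pro}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
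\newtheorem{Def}[Lem]{Definition}
\newtheorem{Cor}[Lem]{Corollary}

\title{On $p$-adic $L$-functions without Shalika models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $p$-adic $L$-functions for all nearly ordinary cohomological cuspidal representations of $\GL(n)$ over $\Q$, and for Rankin--Selberg products on $\GL(n)\times\GL(n')$ of nearly ordinary representations of weight zero over totally real fields. We assume no self-duality, no regularity of the weight and no non-vanishing of $L$-values.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Coates and Perrin-Riou \cite{CPR} conjectured that the critical values of an ordinary motive, twisted by characters of $p$-power conductor, are interpolated by a bounded measure. For $\GL_2$ this goes back to the modular symbols of Mazur--Swinnerton-Dyer and Manin. Over totally real fields the method has been extended to higher rank in three situations:
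\begin{enumerate}[(A)]
\item Representations of $\GL_{2n}$ with a Shalika model, by Ash--Ginzburg \cite{AG}, Gehrmann \cite{Ge} and Dimitrov--Januszewski--Raghuram \cite{DJR}.
\item Products on $\GL_n\times\GL_{n-1}$, by Kazhdan--Mazur--Schmidt \cite{KMS}, Januszewski \cite{Jan} and Liu--Sun \cite{LS}.
\item Representations of $\GL_3$ over $\Q$, by Mahnkopf \cite{Ma1}, Loeffler--Williams \cite{LW} and Dimitrakopoulou--Rockwood \cite{DR}.
\end{enumerate}
Over fields containing a CM field, Liu \cite{Liu} has recently treated $\GL_n\times\GL_n$. The aim of this article is to remove the Shalika model from (A), the restriction on the rank from (C) and, for trivial coefficients, the restriction on the ranks from (B).

Let $F$ be a totally real field and $\cG_p$ the Galois group of its maximal abelian extension unramified outside $p$ and $\infty$. We call a cuspidal representation $\pi$ of $\GL_n(\A)$ \emph{cohomological} if it is unitary and $\pi$ or $\pi\otimes|\det|^{1/2}$ is regular algebraic. Its \emph{weights} at a real place $v$ are the entries $a_{v,1}>\dots>a_{v,n}$ of the infinitesimal character. They are symmetric about $0$ by \cite{Cl}. \emph{Weight zero} means that $a_{v,i}=\frac{n+1}2-i$.

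The weights are \emph{$p$-parallel} if they depend only on the prime $\p\mid p$ induced by $v$. This is automatic if $F=\Q$, if $p$ splits completely, or in weight zero. The \emph{slope} of a character $\nu$ of $F_\p^\ast$ is $\slp(\nu)=-\ord_p(\nu(p))/[F_\p:\Q_p]$. A representation with $p$-parallel weights is \emph{nearly ordinary} if, for all $\p\mid p$, the cuspidal support of $\pi_\p$ consists of characters $\nu_{\p,i}$ of slopes $a_{\p,i}$.

Let $\pi'$ be a second such representation, with weights $b_{v,j}$ and characters $\nu'_{\p,j}$. Let $\varepsilon$ be a sign character of $F_\infty^\ast$. The pair $(s,\varepsilon)$ is \emph{critical} if $s\in a_{v,1}+b_{v,1}+\Z$ and the archimedean factors on both sides of the functional equation of $L(s,\pi\times\pi'\otimes\chi)$, $\chi_\infty=\varepsilon$, are finite at $s$. The value to be interpolated, with the modified Euler factor of Coates and Perrin-Riou, is
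\[
\mathcal L(\chi,s)=L^{p,\infty}(s,\pi\times\pi'\otimes\chi)\prod_{\p\mid p}\ \prod_{a_{\p,i}+b_{\p,j}+s>1/2}\gamma(s,\nu_{\p,i}\nu'_{\p,j}\chi_\p,\psi_\p)^{-1}.
\]
Only the factors at $p$ and $\infty$ are omitted from $L^{p,\infty}$.

\begin{Main}
Let $\pi$ and $\pi'$ be nearly ordinary cohomological cuspidal representations of $\GL_n(\A)$ and $\GL_{n'}(\A)$, $n>n'$. Assume that
\begin{enumerate}[(a)]
\item $n'=1$ and $\pi$ has arbitrary $p$-parallel weights, or
\item $n-n'$ is odd and $\pi,\pi'$ have weight zero.
\end{enumerate}
Then the following holds for every critical pair $(s,\varepsilon)$.
\begin{enumerate}[(i)]
\item There is $\Omega_{s,\varepsilon}\in\C^\ast$ such that $\mathcal L(\chi,s)/\Omega_{s,\varepsilon}\in\Qb$ for all finite order characters $\chi$ of $\cG_p$ with $\chi_\infty=\varepsilon$.
\item There is a unique bounded $\C_p$-valued measure $\mu_{s,\varepsilon}$ on $\cG_p$ which kills the characters of the other signs and satisfies
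\[
\int_{\cG_p}\chi\,d\mu_{s,\varepsilon}=\mathcal L(\chi,s)/\Omega_{s,\varepsilon}
\]
for all these $\chi$.
\item Suppose that $(s+j,\varepsilon\sgn^j)$ is also critical. If $nn'$ is odd, suppose that $s$ and $s+j$ lie on the same side of $1/2$. Then, on each connected component of the character space of $\cG_p$, the measure $\mu_{s+j,\varepsilon\sgn^j}$ is a non-zero multiple of $\mathbf N^j\mu_{s,\varepsilon}$, where $\mathbf N$ is the $p$-adic avatar of $|\cdot|$.
\end{enumerate}
\end{Main}

In weight zero there are no critical points if $n\equiv n'\bmod 2$ and $n,n'\ge2$. So the theorem covers every critical value of every product of weight zero, apart from the classical case $n=n'=1$. For instance, it gives the $p$-adic $L$-function of $\Sym^aE\otimes\Sym^bE'$ for two ordinary non-CM elliptic curves over $\Q$ whenever $a+b$ is odd.

The main steps are:
\begin{itemize}
\item A factorization principle for measures (Proposition \ref{factor})
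\item A non-vanishing theorem for central values (Theorem \ref{nonvan})
\item An interpolation formula for pairs of Eisenstein classes (Proposition \ref{interpo})
\item Variation of these classes in families (Proposition \ref{family})
\end{itemize}

Let us describe how they fit together. Following an idea of Mahnkopf \cite{Ma1,Ma2}, we realize $L(s,\pi\times\pi')$ as a factor of an $L$-function on $\GL_{M+1}\times\GL_M$. We use Eisenstein series on both groups, attached to isobaric sums
\[
\Pi_\alpha=(\pi\otimes\alpha)\boxplus\kappa\boxplus\rho,\qquad \Sigma_\beta=(\pi'\otimes\beta)\boxplus\tau\boxplus\phi .
\]
There are two obstacles.

The first is that the other factors must not vanish. If two weights of $\pi$ differ by one, the central value $L(1/2,\pi\times\tau)$ is unavoidable. Moreover $\tau$ has to be ordinary, which is a $p$-adic condition on its Hecke eigenvalues. We induce $\tau$ from a unitary group of large rank, with consecutive weights and Steinberg components at $p$. These local conditions force ordinarity. In Section \ref{aux} we show that they are compatible with non-vanishing, by a Burger--Sarnak principle for periods against Eisenstein series. The new gaps created by $\tau$ are filled by $\rho$, which only has to be ordinary for a large parabolic subgroup.

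The second obstacle is that the denominators of Eisenstein classes are unknown. They turn out to be irrelevant. Hida theory gives a two-variable measure whose values have the form $A(\alpha\beta)B(\alpha)C(\beta)$. Here $A$ is the function we want, and $B,C$ contain everything we do not control. In Section \ref{prelim} we show that this shape alone forces $A$ to come from a measure.

We end with some comments on what is not proved. We do not identify the periods or the constants in (iii). Our measures have coefficients in the completed maximal unramified extension of a $p$-adic field, up to a scalar. Near ordinarity is stronger than the weak ordinarity of \cite{Ge}. Finally, as in \cite{AG}, we do not show that the measure is non-zero when the centre is the only critical point.

\bigskip
\textbf{Notions and Notations.} We fix an isomorphism $\C\cong\Qb_p$ and put $d=[F:\Q]$. The character $\psi$ of $\A/F$ has conductor $\mathcal O_\p$ at all $\p\mid p$. We let $R$ be the valuation ring of a finite extension of $\Q_p$, which we enlarge finitely many times without comment, and $\breve R$ the completion of its maximal unramified extension. Parabolic induction is normalized. A \emph{standard module} is a representation induced from essentially square-integrable ones in Langlands order. Its generic constituent is a subrepresentation, and it embeds into the space of Whittaker functions \cite{JS2}. At every place, the exponents of a unitary cuspidal representation of $\GL_m$ have absolute value at most
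\begin{equation}\label{LRS}
1/2-1/(m^2+1)
\end{equation}
(Luo--Rudnick--Sarnak, see \cite{MS}).

\section{Preliminaries on measures and perfect complexes}\label{prelim}
Let $\Gamma$ be a free $\Z_p$-module of finite rank, $\Lambda=R[[\Gamma]]$, and $\hG$ the group of finite order characters of $\Gamma$. A bounded measure which vanishes on $\hG$ is zero. Hence finitely many non-zero measures have a common non-zero in $\hG$. A \emph{generic} character is one outside the zero set of a suitable non-zero measure.

\subsection{Factorization of measures}
\begin{Pro}\label{factor}
Let $0\ne\cF\in R[[\Gamma\times\Gamma]]$. Suppose that there are functions $A,B,C\colon\hG\to\C_p$ with
\[
\cF(\alpha,\beta)=A(\alpha\beta)B(\alpha)C(\beta)\qquad\forall\alpha,\beta\in\hG .
\]
Then there is a factorization $\cF(\alpha,\beta)=\mathcal A(\alpha\beta)\mathcal B(\alpha)\mathcal C(\beta)$ with $\mathcal A,\mathcal B,\mathcal C\in\breve R[[\Gamma]]$ such that $A,B,C$ are non-zero constant multiples of $\mathcal A,\mathcal B,\mathcal C$ on all of $\hG$.
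\end{Pro}
\begin{proof}
\emph{Step 1: The divisor.} The ring $R[[\Gamma\times\Gamma]]$ is factorial. We may assume that $\cF$ has non-zero reduction. The number of its prime factors is at most the order of vanishing of this reduction. So, after enlarging $R$, they remain prime over every finite extension.

Let $T_1,T_2,T_3$ be translations by elements of the three subgroups $\{(a,1)\}$, $\{(1,b)\}$, $\{(c,c^{-1})\}$ of $\hG^2$. Each of the three factors of $\cF$ is invariant under one of them. Hence
\[
\cF\cdot T_1T_2\cF\cdot T_1T_3\cF\cdot T_2T_3\cF=T_1\cF\cdot T_2\cF\cdot T_3\cF\cdot T_1T_2T_3\cF .
\]
Let $P$ be a prime factor of $\cF$. Suppose that the ideal $(P)$ has an infinite orbit under each subgroup. Then we can choose $T_1,T_2,T_3$ successively so that $P$ divides none of the seven translates above, a contradiction. So one orbit is finite. As $\hG$ is divisible, the corresponding subgroup fixes $(P)$.

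After a change of coordinates it is the first subgroup. If $P(x,y)=0$, then $P(xa,y)=0$ for all $a\in\hG$, so $P(\cdot,y)=0$. By the Nullstellensatz $P$ divides each of its coefficients as a power series in the first variable. Primes of $\Lambda$ stay prime in a power series ring over $\Lambda$. Thus, up to a unit, $P$ depends only on the second variable. We conclude that
\[
\cF=A_0(\alpha\beta)B_0(\alpha)C_0(\beta)\cF_1
\]
with $A_0,B_0,C_0\in\Lambda$ and a unit $\cF_1$.

\emph{Step 2: The unit.} Consider the unit in four variables
\[
q(a,b;\alpha,\beta)=\frac{\cF_1(a\alpha,b\beta)\cF_1(\alpha,\beta)}{\cF_1(a\alpha,\beta)\cF_1(\alpha,b\beta)} .
\]
At generic finite order points it equals $A_1(ab\chi)A_1(\chi)/A_1(a\chi)A_1(b\chi)$, where $A_1=A/A_0$ and $\chi=\alpha\beta$. So $q$ is a symmetric $2$-cocycle in $(a,b)$, generically and hence identically.

Let $\Gamma'$ be a finite quotient of $\Gamma$. The cocycle $q(a,b;1,1)$ defines a commutative extension of $\operatorname{Spec}\breve R[\Gamma']$ by $\mathbb G_m$. Its splittings form a torsor under the Cartier dual, which is the constant group $\Gamma'$ (see \cite{Wa}). This torsor is \'etale, so it has a point over $\breve R$. An inverse limit of non-empty finite sets is non-empty. We obtain $u\in\breve R[[\Gamma]]^\ast$ with $q(a,b;1,1)=u(ab)/u(a)u(b)$. This yields a factorization $\cF=\mathcal A\mathcal B\mathcal C$ of the required shape.

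\emph{Step 3: Comparison.} If $\mathcal B(\alpha)\ne0$, a generic choice of $\beta$ shows that $B(\alpha)\neq0$. The same holds for $\mathcal C$. Given $\chi\in\hG$, we therefore have
\[
A(\chi)=\mathcal A(\chi)\cdot(\mathcal B/B)(\alpha)\cdot(\mathcal C/C)(\chi/\alpha)
\]
for generic $\alpha$, and the last two factors are non-zero. So $A$ and $\mathcal A$ have the same zeros. Put $r=A/\mathcal A$ away from them. Replacing $(\chi,\alpha)$ by $(\chi\delta,\alpha\delta)$ shows that $r(\chi\delta)/r(\chi)$ does not depend on $\chi$. It is thus a character of $\delta\in\hG$, and equals $\delta(g)$ for some $g\in\Gamma$.

Multiply $\mathcal A$ by $[g]$ and $\mathcal B,\mathcal C$ by $[g]^{-1}$. Then $A$ is a multiple of $\mathcal A$. Taking $\beta$, resp.\ $\alpha$, generic gives the claim for $B$, resp.\ $C$.
\end{proof}

\subsection{Lifting eigenclasses}
Let $\mathcal P$ be a perfect complex of $\Lambda$-modules on which a commutative $\Lambda$-algebra $\mathbb T$ acts in the derived category. Let $I$ be the kernel of a $\Lambda$-algebra map $\mathbb T[1/p]\to\Lambda[1/p]$. We write $\mathcal E^j$, resp.\ $\mathcal E^j(\gamma)$ for $\gamma\in\hG$, for the $I$-power torsion in $\HH^j(\mathcal P)[1/p]$, resp.\ in $\HH^j(\mathcal P\otimes^L_\gamma\Qb_p)$.

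\begin{Lem}\label{lift}
Suppose that $d_j=\dim\mathcal E^j(\gamma)$ is independent of $\gamma$ for every $j$. Then the specializations of $\mathcal E^j$ span $\mathcal E^j(1)$.
\end{Lem}
\begin{proof}
Cohomology and $I$-power torsion commute with specialization at generic $\gamma$. So $\mathcal E^j$ has rank $d_j$. Let $\Lambda_1$ be the completion of $\Lambda[1/p]$ at the trivial character. The image of $\mathbb T$ is finite over $\Lambda$. Hence $\mathcal P\otimes\Lambda_1$ has a direct summand $\mathcal P_1$ belonging to the maximal ideal that contains $I$.

A minimal representative of $\mathcal P_1$ has rank $d_j$ in degree $j$. Its cohomology contains $\mathcal E^j\otimes\Lambda_1$, which also has rank $d_j$. So all differentials vanish and $\HH^j(\mathcal P_1)$ is free. It has a submodule of full rank killed by a power of $I$, and is therefore itself killed by this power. Thus it equals $\mathcal E^j\otimes\Lambda_1$.
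\end{proof}

\section{Local zeta integrals}\label{local}
In this section $F$ is a non-archimedean local field with valuation ring $\mathcal O$ and maximal ideal $\p$. In the first two subsections its residue characteristic is $p$. We embed $H=\GL_M$ into $G=\GL_{M+1}$ by $h\mapsto\diag(h,1)$. For Whittaker functions $W,W'$ with respect to $\psi,\psi^{-1}$ we write $Z(s,W,W')=\int W(h)W'(h)|\det h|^{s-1/2}dh$ for the zeta integral of \cite{JPSS}.

\subsection{Ordinary stabilizations}\label{stab}
Fix $N$ and weights $x_1>\dots>x_N$, and put $\mu_i=x_i+i-\frac{N+1}2$. For $0\le 2l<N$ let $P\subset\GL_N$ be the upper parabolic subgroup of type $(l,1,\dots,1,l)$. It is the Borel subgroup $B$ if $l=0$. A bar denotes the opposite group. Let $t=\diag(p^{m_1},\dots,p^{m_N})$, where $m_i-m_{i+1}$ is $0$ inside a block and $1$ between blocks. As in \cite{Lo} we put, for $r\geq1$,
\[
V_r=\{g\in\GL_N(\mathcal O)\cap t^r\GL_N(\mathcal O)t^{-r}\mid (g\bmod\p)\in\bar B\},\qquad U_r=t^{-r}V_rt^r .
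\]
Modulo $p^r$ these groups lie in $\bar P$ and $P$ respectively. Let $N_0$ be the group of integral points of the unipotent radical of $P$. The normalized Hecke operator attached to $U_rtU_r$ is
\[
\mathbf U=p^{[F:\Q_p]\sum m_i\mu_i}\sum_{n\in N_0/tN_0t^{-1}}nt .
\]

\begin{Def}
A standard module $\Pi$ of $\GL_N(F)$ is $l$-ordinary if
\begin{itemize}
\item its cuspidal support consists of characters $\nu_1,\dots,\nu_N$ of strictly decreasing slopes,
\item $\sum_{j\le i}\slp(\nu_j)=\sum_{j\le i}x_j$ for $l\le i\le N-l$ and for $i=N$, and
\item in case $l>0$, it is irreducible, and the first $l$ and the last $l$ characters form segments of unramified characters.
\end{itemize}
\end{Def}

For large $r$, the formula $\langle\nu\rangle(g)=\prod_{l<i\le N-l}\nu_i(g_{ii})$ defines a character of $U_r$ and of $V_r$. Let $f$, resp.\ $f_r$, be the element of $I(\nu)=\Ind_{\bar B}^{\GL_N}\nu$ with support $\bar BU_r$, resp.\ $\bar BV_r$, which equals $\langle\nu\rangle$ on $U_r$, resp.\ $V_r$. The function $f$ does not depend on $r$.

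\begin{Lem}\label{line}
Let $\Pi$ be $l$-ordinary. There is a map $I(\nu)\to\Pi$ compatible with Whittaker functionals. The image of $f$ is non-zero and spans the part of $\Pi^{U_r,\langle\nu\rangle}$ on which the eigenvalues of $\mathbf U$ are units. Moreover, $p^{r[F:\Q_p]\sum m_i\mu_i}\,t^r\mathbf U^{-r}f=f_r$.
\end{Lem}
\begin{proof}
As the slopes decrease, $\nu_j\ne\nu_i|\cdot|$ for $i<j$. So the generic constituent is a quotient of $I(\nu)$ by \cite[Theorem 6.1]{Ze}. This gives the map. The Jacquet integral of $f$ is a non-zero volume.

Put $c=(\nu\delta_{\bar B}^{1/2})(t)$. Comparing supports gives $t^rf=c^rf_r$ and $\sum ntf=cf$. This proves the last formula and shows that the $\mathbf U$-eigenvalue of $f$ is a unit.

The part of $\Pi^{U_r,\langle\nu\rangle}$ on which $\mathbf U$ is invertible injects into the Jacquet module for $P$. By the geometric lemma the eigenvalues there have valuations
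\[
[F:\Q_p]\sum_im_i\bigl(x_i-\slp(\nu_{w(i)})\bigr)
\]
for permutations $w$. This is positive unless $w$ preserves the blocks. Now $\Pi$ has no more constituents than $\St_l\times\nu_{l+1}\times\dots\times\nu_{N-l}\times\St_l$, with suitable unramified twists of the Steinberg representations. So the unit part of the Jacquet module is $\St_l\otimes\nu_{l+1}\otimes\dots\otimes\St_l$. The Iwahori invariants of $\St_l$ form a line, and the claim follows.
\end{proof}

\subsection{Computation of modified Euler factors}
Take $N=M+1$ and $P$ as above. On $H$ we use the Borel subgroup $B_H$, and we mark the corresponding objects by a prime. Let $u\in G(\Z)$ be the matrix with rows $e_1+\dots+e_{M+1},\,e_M,\,e_{M-1},\dots,e_1$.

\begin{Lem}\label{orbit}
Over any ring, let $h\in\bar B_H$ satisfy $uhu^{-1}\in\bar P$. Then $h_{jj}=1$ for $l<j\le M-l$, and $(uhu^{-1})_{ii}=1$ for $l<i\le M+1-l$. The map $h\mapsto(\bar Buh,\bar B_Hh)$ is an open immersion $H\to\bar B\backslash G\times\bar B_H\backslash H$ over $\Z$.
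\end{Lem}
\begin{proof}
Let $1\le j\le M$ with $l\le j\le M+1-l$. Acting on rows, $h$ preserves the span of the first $M+1-j$ rows of $u$. So it preserves $\langle e_{j+1},\dots,e_M\rangle$ and fixes $e_1+\dots+e_M$ modulo this submodule. It also preserves $\langle e_1,\dots,e_j\rangle$. Hence it fixes $e_1+\dots+e_j$. Taking differences gives the first claim.

For $l=0$ we get $h=1$. So the orbit map is a monomorphism of smooth schemes of the same relative dimension, and thus an open immersion.
\end{proof}

We put $Q_r=H(F)\cap u^{-1}V_ru\cap V'_r$.

\begin{Pro}\label{euler}
Let $\nu$ belong to an $l$-ordinary representation of $G(F)$ and $\nu'$ to a $0$-ordinary representation of $H(F)$. Assume that the first $l$ and the last $l$ characters $\nu'_j$ are unramified. Then, for large $r$,
\[
Z(s,u^{-1}W_{f_r},W_{f'_r})=c(\nu)c'(\nu')\vol(Q_r)\prod_{i+j\le M+1}\gamma(s,\nu_i\nu'_j,\psi)^{-1}
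\]
with signs $c(\nu)$ and $c'(\nu')$.
\end{Pro}
\begin{proof}
Li, Liu, Su and Sun prove that, for $\varphi\in I(\nu)$ and $\varphi'\in I(\nu')$,
\[
\int_{H(F)}\varphi(uh)\varphi'(h)|\det h|^{s-1/2}dh=\pm\prod_{i+j\le M+1}\gamma(s,\nu_i\nu'_j,\psi)\cdot Z(s,W_\varphi,W_{\varphi'})
\]
for $(s,\nu,\nu')$ in an open set containing $s=1/2$ and all unitary characters \cite[Section 1.4]{LLSS}. The sign is a fixed product of values $\nu_i(-1)$ and $\nu_j'(-1)$. They use another integral point of the open orbit, which changes only this sign.

Take $\varphi=u^{-1}f_r$ and $\varphi'=f'_r$. If $h$ is in the support of the integrand, its pair of flags is congruent to the base point modulo $\p$. By Lemma \ref{orbit} we get $h\in H(\mathcal O)$, and so $h\in Q_r$. The same lemma over $\mathcal O/p^r$ shows that the integrand is $1$ on $Q_r$. So the integral equals $\vol(Q_r)$. The resulting identity is rational in the unramified twists of $\nu,\nu'$, and therefore holds in general.
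\end{proof}

\subsection{The places away from $p$}
Let $\Pi(X)$ be a representation of $G(F)$ induced from generic irreducible representations, one of which is twisted by the unramified character with value $X$ on a uniformizer. Define $\Sigma(Y)$ on $H(F)$ in the same way. We realize them on spaces independent of $X,Y$. Assume that they are irreducible outside the zeros of non-zero polynomials $D(X)$, $D'(Y)$.

Let $Z^\circ(v,v')$ be the value at $s=1/2$ of $Z(s,W_v,W_{v'})/L(s,\Pi(X)\times\Sigma(Y))$. This quotient is a Laurent series in $|\mathcal O/\p|^{-s}$ with coefficients in $\C[X^{\pm1},Y^{\pm1}]$. By \cite{JPSS} it is a Laurent polynomial for each $(X,Y)$, and hence identically, since $\C$ is uncountable. So $Z^\circ(v,v')\in\C[X^{\pm1},Y^{\pm1}]$. Again by \cite{JPSS}, the form $Z^\circ$ is non-zero wherever both representations are standard modules.

\begin{Lem}\label{tame}
Let $K,K'$ be sufficiently small compact open subgroups, and $w,w'$ linear forms on the spaces of $K$-, resp.\ $K'$-invariants. There are $e\ge0$ and finitely many Hecke operators $h_i$, $h'_i$ of these levels, with coefficients in $\C[X^{\pm1}]$, resp.\ $\C[Y^{\pm1}]$, such that
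\[
\sum_iZ^\circ(h_iv,h'_iv')=D(X)^eD'(Y)^e\,w(v)w'(v')
\]
for all invariant vectors $v,v'$.
\end{Lem}
\begin{proof}
By the Nullstellensatz, a power of $DD'$ is a finite sum $\sum c_iZ^\circ(v_i,v'_i)$ with monomials $c_i$. Let $K,K'$ fix all $v_i,v'_i$. By Burnside's theorem the Hecke algebra surjects onto $\operatorname{End}(\Pi(X)^K)$ whenever $D(X)\ne0$. So a power of $D$ times the endomorphism $v\mapsto w(v)v_i$ comes from a Hecke operator with polynomial coefficients. The same holds on $H$.
\end{proof}

\section{Auxiliary representations}\label{aux}
From now on $F$ is again totally real.

\subsection{A non-vanishing theorem}
\begin{Thm}\label{nonvan}
Let $\mathcal S$ be a finite set of cohomological cuspidal representations of general linear groups over $F$, and let $m$ be a sufficiently large odd integer. Let $x_{v,1}>\dots>x_{v,m}>0$ be $p$-parallel numbers, all in $\Z$ or all in $\frac12+\Z$. Let $\mathcal N$ be a finite set of characters of the groups $F_\p^\ast$, $\p\mid p$. Then there is a cohomological cuspidal representation $\tau$ of $\GL_{2m}(\A)$ with weights $\pm x_{v,i}$ such that
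\begin{enumerate}[(i)]
\item for $\p\mid p$ we have $\tau_\p=(\St_m\otimes\nu_+)\times(\St_m\otimes\nu_-)$, where $\nu_\pm\notin\mathcal N$ are unramified of slopes $\pm\frac1m\sum_ix_{\p,i}$, and
\item the complete $L$-value $L(1/2,\sigma\times\tau)$ is non-zero for all $\sigma\in\mathcal S$.
\end{enumerate}
\end{Thm}

If the $x_{v,i}$ are consecutive, then (i) implies that $\tau$ is nearly ordinary. The method of proof, weak containment followed by isolation, is due to Burger and Sarnak \cite{BS}; see also \cite{Pr}, \cite{SV} and \cite{ILM}. The new point is that we integrate against an Eisenstein series, which is not square-integrable. This is what allows $\sigma$ to be non-self-dual.

\emph{The setting.} Let $\mathcal K/F$ be a CM quadratic extension in which all $\p\mid p$ split. Choose a prime $\mathfrak P$ over each $\p$, and use the corresponding CM type. Let $\xi$ be a unitary Hecke character of $\mathcal K$, unramified at $p$, of infinity type $(z/\bar z)^{\iota}$ at every place. Here $\iota\in\{0,\frac12\}$ is congruent to the $x_{v,i}$.

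Take the distinct cuspidal constituents of the base changes of the $\sigma\in\mathcal S$. Add finite order characters until the total rank is $N=(m-1)/2$, and twist everything by $\xi$. Call the results $\Xi_i$. We make $\xi\xi^c$ very ramified at an auxiliary split place. Then the $\Xi_i$ and their conjugate duals are pairwise distinct.

In this subsection $\mathbf H=\mathrm U(W)$ for a split Hermitian space $W$ of dimension $2N$, and $\mathbf G=\mathrm U(W\oplus\mathcal Ke)$ with $\langle e,e\rangle=1$. We write $[\mathbf H]=\mathbf H(F)\backslash\mathbf H(\A)$. Let $\mathcal I$ be the unitary representation of $\mathbf H(\A)$ induced from $\bigotimes\Xi_i^\vee$. The Eisenstein map is injective on $\mathcal I$, as one sees from its constant term. Fix a further split place $w$, and let $T$ consist of $w$ and the places above $p$ and $\infty$.

\begin{Lem}\label{localperiod}
Let $\sigma_\p$, $\p\mid p$, be unitary twists of $\St_m$, and let $\sigma_w$ be unitary supercuspidal. There are discrete series $\sigma_v$, $v\mid\infty$, with infinitesimal characters $(x_{v,i}-\iota)_i$, an irreducible summand $\mathcal I'\subset\mathcal I_T$, and a vector $v_T\in\mathcal I'$, finite under a maximal compact subgroup, with the following property. The representation $\sigma_T$ lies in the spectral support of the positive distribution
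\[
J(f)=\int_{\mathbf H(F_T)}f(h)\langle hv_T,v_T\rangle\,dh,\qquad f\in C_c^\infty(\mathbf G(F_T)).
\]
\end{Lem}
\begin{proof}
Consider a torus element of $\mathbf H$ with eigenvalues $h_i$. Up to logarithms, the Harish-Chandra function of $\mathbf G$ is that of $\mathbf H$ times $\prod\max(|h_i|,|h_i|^{-1})^{-1/2}$. By \eqref{LRS} it is integrable against the coefficients of $\mathcal I_T$. The Plancherel formula gives $J=\int J_\sigma\,d\sigma$, where
\[
J_\sigma(f)=\int_{\mathbf H(F_T)}\tr\bigl(\sigma(h^{-1})\sigma(f)\bigr)\langle hv_T,v_T\rangle\,dh
\]
is continuous in the tempered representation $\sigma$. So it suffices to find, at each place, matrix coefficients whose product has non-zero integral over $\mathbf H$.

Let $v\mid\infty$. By \cite[Theorems 12.4.1 and 7.2.1]{BP} every tempered Vogan packet for the pair contains a member for which this integral is non-zero. The parameter of $\mathcal I_v$ factors through a minimal Levi subgroup of the quasi-split group. So its Vogan packet consists of the summands of $\mathcal I_v$, and the claim follows.

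At the finite places of $T$ the pair is $\GL_m\supset\GL_{m-1}$, and both representations are unitary and generic. Let $N_{\mathbf H}$ be the upper unipotent subgroup. The Kirillov model of $\sigma_v^\vee$ contains $C_c^\infty(N_{\mathbf H}\backslash\mathbf H,\psi)$, with its $L^2$ inner product. Hence, for $\varphi\in C_c^\infty(\mathbf H(F_v))$, the function $\varphi^\ast\ast(\psi\,dn)\ast\varphi$ is the restriction of a matrix coefficient.

By \cite[Proposition 2.3]{LM}, the Whittaker integrals of matrix coefficients of a given level stabilize on one compact open subgroup of $N_{\mathbf H}$, uniformly over all irreducible representations. Moreover they do not vanish identically on a generic representation. The first assertion shows that we may replace $N_{\mathbf H}$ by this subgroup in the convolution. The second then gives a non-zero integral for suitable $\varphi$.
\end{proof}

Choose $v^T\in\mathcal I^T$ such that $v\mapsto\Eis(v\otimes v^T)(1)$ is non-zero on $\mathcal I'$. Put $E=\Eis(v_T\otimes v^T)$. By irreducibility there is $\theta\in C_c^\infty(\mathbf H(F_T))$ with $\Eis(\theta v\otimes v^T)(1)=\langle v,v_T\rangle$ for all smooth $v\in\mathcal I'$.

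Fix a compact open subgroup $K^T\subset\mathbf G(\A^T)$ whose intersection with $\mathbf H$ fixes $v^T$, and a $K^T$-stable lattice $\mathcal M$ containing $e$. For a power $q$ of a fixed rational prime not below $T$, put
\[
K(q)=\{g\in K^T\mid ge-e\in q\mathcal M\},\qquad k_f(x,y)=\sum_{\gamma\in\mathbf G(F)}(f\otimes1_{K(q)})(x^{-1}\gamma y).
\]
Note that $K(q)\cap\mathbf H$ does not depend on $q$. We give it volume one. We call $f$ \emph{cuspidal} if it lies in the Bernstein component of $\sigma_w$. For cuspidal $f$ the kernel $k_f$ is cuspidal and rapidly decreasing.

\begin{Lem}\label{bound}
For cuspidal $f=f^\ast$ and every $\epsilon>0$ we have
\[
\iint_{[\mathbf H]^2}|k_f(x,y)E(x)E(y)|\,dx\,dy\ll_{f,\epsilon}q^\epsilon .
\]
\end{Lem}
\begin{proof}
Write a point of a Siegel set as $x=a\omega$. Here $\omega$ lies in a fixed compact subset of $\mathbf H(\A)$, and $a$ has positive real coordinates $t_1\gg\dots\gg t_N\gg t_{N+1}=1$. If $k_f(x,y)\ne0$, then $t_1(x)\asymp t_1(y)$.

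Unfolding bounds $\int|k_f(x,y)|\,dy$ by a constant times the number of vectors $\gamma e-e$ that contribute. These lie in $q$ times a fixed lattice, and become bounded after applying $a^{-1}$. Hence
\begin{equation}\label{count}
\int_{[\mathbf H]}|k_f(x,y)|\,dy\ll(1+t_1/q)^{O(1)} .
\end{equation}

Suppose that $t_1\ge q^{1+\epsilon}$, and put $\vartheta=(t_1/q)^{1/(N+1)}$. Let $i\le N$ be maximal with $t_i\ge q\vartheta^{N+2-i}$. Then $t_i/t_{i+1}\ge\vartheta$ and $t_i\ge q\vartheta$. Let $\mathbf N_i$ be the unipotent radical of the $i$-th maximal parabolic subgroup of $\mathbf G$. Its Lie algebra is $\mathfrak n_1\oplus\mathfrak n_2$, where $\mathfrak n_1$ is the part in $\mathbf H$ and $\mathfrak n_2$ is the sum of the root spaces that move $e$.

Break up $k_f(x,y)$ into cosets $\mathbf N_i(F)\gamma$, choosing $\gamma$ with $x^{-1}\gamma y$ in the support. There are $t_1^{O(1)}$ such cosets. Apply Poisson summation to
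\[
X\longmapsto(f\otimes1_{K(q)})(x^{-1}\exp(X)\gamma y).
\]
At the finite places this function has bounded support. It is invariant under $\mathcal M_1\oplus q\mathcal M_2$ for fixed lattices $\mathcal M_j\subset\mathfrak n_j$, because commutators lie in $\mathfrak n_1$. At infinity it is a function of $\operatorname{Ad}(a^{-1})X$ from a bounded subset of $C_c^\infty$. The map $\operatorname{Ad}(a^{-1})$ has norm $\ll\vartheta^{-1}$ on $\mathfrak n_1$ and $\ll(q\vartheta)^{-1}$ on $\mathfrak n_2$. So the non-zero frequencies contribute $\ll_At_1^{O(1)}\vartheta^{-A}$. The zero frequency vanishes by cuspidality. Since $\vartheta$ exceeds a fixed positive power of $t_1$, we get $k_f(x,y)\ll_At_1^{-A}$ for all $A$. This range therefore contributes $O(1)$.

In the remaining range we use $2|E(x)E(y)|\le|E(x)|^2+|E(y)|^2$ and \eqref{count}. The cuspidal exponents of $E$ are imaginary. So $|E(a\omega)|\ll\delta_B(a)^{1/2}t_1^\epsilon$ by \cite[Lemma I.4.1]{MW}. Hence the integral of $|E|^2$ over $t_1\ll q^{1+\epsilon}$ is $q^{O(\epsilon)}$, which proves the lemma.
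\end{proof}

\begin{proof}[Proof of Theorem \ref{nonvan}]
Let $\mathcal T$ be the set of $T$-components of the cuspidal representations of $\mathbf G(\A)$ which are supercuspidal at $w$ and on which $\varphi\mapsto\int_{[\mathbf H]}\varphi\bar E$ is non-zero. Put $\|h\|_{\mathcal T}=\sup_{\sigma\in\mathcal T}\|\sigma(h)\|$. We claim that $\sigma_T$ lies in the closure of $\mathcal T$.

Let $f$ be cuspidal and $h=h_0^\ast\ast h_0$ with $h_0\in C_c^\infty(\mathbf G(F_T))$. Put $f_1=\theta\ast f^\ast$ and $g_k=f_1\ast h^{\ast k}\ast f$. The support of $g_k$ grows at most exponentially in $k$. So we can choose $q\le C^k$ such that every $\gamma$ contributing to $k_{g_k}(1,y)$, $y\in\mathbf H(\A)$, satisfies $\gamma e=e$. Indeed, $\gamma e-e$ has exponentially bounded size at $T$ and is divisible by $q$. Unfolding gives
\[
J(f^\ast\ast h^{\ast k}\ast f)=\int_{[\mathbf H]}k_{g_k}(1,y)E(y)\,dy=\frac1{\vol K(q)}\int_{[\mathbf G]}k_{f_1}(1,x)\,(h^{\ast k}\Phi)(x)\,dx,
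\]
where $\Phi(x)=\int_{[\mathbf H]}k_f(x,y)E(y)\,dy$.

Only representations with $T$-component in $\mathcal T$ occur in the cusp form $\Phi$. Lemma \ref{bound} for $f^\ast\ast f$ gives $\|\Phi\|^2\ll q^\epsilon\vol K(q)$. Moreover,
\[
\|k_{f_1}(1,\cdot)\|^2=\vol K(q)\,k_{f_1\ast f_1^\ast}(1,1)\ll\vol K(q).
\]
Hence $J(f^\ast\ast h^{\ast k}\ast f)\ll_\epsilon C^{\epsilon k}\|h\|_{\mathcal T}^k$. Apply H\"older's inequality to the spectral measure of $h$, let $k\to\infty$ and then $\epsilon\to0$. We obtain
\[
J(f^\ast\ast h\ast f)\le J(f^\ast\ast f)\,\|h\|_{\mathcal T}.
\]
So the part of the support of $J$ in the Bernstein component of $\sigma_w$ is weakly contained in $\mathcal T$. The claim follows from Lemma \ref{localperiod}.

Take a cuspidal representation as above whose $T$-component is close to $\sigma_T$. By \cite{Mok} it has a conjugate self-dual base change $\tau_1$ to $\GL_m$ over $\mathcal K$, compatible at split places and with infinitesimal characters. It is cuspidal because of $w$.

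At a complex place $\tau_1$ is induced from characters $z^{y_i}\bar z^{y'_i}$ with $y_i-y_i'\in\Z$ and $\{-y'_i\}=\{y_i\}$. The $y_i$ are close to the distinct integers $x_{v,i}-\iota$. So $y_i+y'_i$ is close to an integer, which must be $0$ by \eqref{LRS}. Then $y'_i=-y_i$, so $2y_i\in\Z$ and $y_i=x_{v,i}-\iota$.

At $\mathfrak P$ the cuspidal support of $\tau_1$ is close to that of $\sigma_\p$. It contains a character of exponent close to $(m-1)/2$. By \eqref{LRS} this forces $\tau_{1,\mathfrak P}$ to be a twist of $\St_m$ close to $\sigma_\p$.

Let $\tau$ be the automorphic induction of $\tau_1\otimes\xi$ to $F$ (see \cite{AC,He}). Its weights are the distinct numbers $\pm x_{v,i}$, so it is cuspidal. If the $\sigma_\p$ are generic unramified twists of $\St_m$, then $\nu_\pm\notin\mathcal N$. The slopes in (i) are read off from the infinity type of the central character of $\tau_1\otimes\xi$.

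Finally we use \cite[Section 1.2]{BPC}. It says that a non-zero period of a cusp form on $\mathbf G$ against an Eisenstein series on $\mathbf H$ implies the non-vanishing of the central Rankin--Selberg value of their base changes, provided that the cuspidal constituents are distinct and none on one side is dual to one on the other. These conditions hold here. So $L(1/2,\Xi_i\times\tau_1)\ne0$ for all $i$, which gives (ii).
\end{proof}

\subsection{Completion of the pair $(\pi,\pi')$}\label{completion}
We need a second, elementary source of ordinary representations. Let $k\ge1$. There is a cyclic CM extension of $F$ of degree $2k$ in which all $\p\mid p$ split completely. To get one, multiply an odd quadratic Dirichlet character by an even one of order $2k$, both trivial at $p$ and of suitable prime conductors.

Given $k$ distinct positive $p$-parallel weights, all in $\Z$ or all in $\frac12+\Z$, distribute them and their negatives over the primes above each $\p$, giving conjugate primes opposite weights. There is a unitary Hecke character with the corresponding infinity type which is unramified at $p$. Its automorphic induction is a nearly ordinary cohomological cuspidal representation of $\GL_{2k}(\A)$ with the given weights. We say that it is \emph{of CM type}.

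Let $\pi,\pi'$ be as in the Main Theorem. We call $\lambda=\chi|\cdot|^{s-1/2}$ \emph{critical} if $\chi$ is a finite order character of $\cG_p$ and $(s,\chi_\infty)$ is critical. We put
\[
A(\lambda)=\mathcal L(\chi,s).
\]
If $nn'$ is odd, we fix one side of $1/2$ and consider only critical characters on this side. Throughout, $\alpha$ is a totally even finite order character of $\cG_p$ and $\beta$ is a critical character. Fix finite sets $\mathcal X$ of such $\alpha$ and $\mathcal Y$ of such $\beta$.

Put $n_0=\lfloor(n-n'-1)/2\rfloor$ and $a_\ast=a_{n_0+1}$; we drop the place $v$ from the notation. The weights of $\pi'\otimes\beta$ lie between $-a_\ast$ and $a_\ast$. If $n-n'$ is odd, there is exactly one of them in each gap of $\pi$ in this range.

If $nn'$ is odd, one of the two gaps next to $0$ is empty. We fill it with a character $\eta=\eta_0|\cdot|^{\pm1/2}$, where $\eta_0$ has finite order. We choose its signs such that $1/2$ is critical for $\pi\otimes\eta$. We let it ramify at a place outside $p$ where $\pi'$ does not, and we make all $\nu_{\p,i}\alpha_\p\eta_\p$, $\alpha\in\mathcal X$, ramified. If $nn'$ is even, $\eta$ is omitted.

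If $n_0=0$, nothing else is needed and we put $l=0$. Otherwise we choose four more representations, in the following order.
\begin{itemize}
\item In case (b) put $z=0$ and omit $\kappa$. In case (a) take $z$ with $2z>n$ and $a_\ast+n_0+z\ge a_1$ at all places. Let $\kappa$ on $\GL_{2z}$ be of CM type. Its positive weights are those of $a_\ast+1,\dots,a_\ast+n_0+z$ which are not weights of $\pi$. It will be modified by a twist in the proof below.
\item Let $\tau$ on $\GL_{2m}$, $2m>n+2z$, be given by Theorem \ref{nonvan} for $\mathcal S=\{\kappa,\ \pi\otimes\alpha\ (\alpha\in\mathcal X)\}$ and the weights $a_\ast+\frac12,\dots,a_\ast+m-\frac12$.
\item Take a large odd $l$ with $k=l-m+n_0+z>m$, and put $c=n+2z+2l+1$. Let $\rho$ on $\GL_{2l}$ be given by Theorem \ref{nonvan}, where $\mathcal S$ consists of $\tau$ and the unitary twists of the $\pi'\otimes\beta$, $\beta\in\mathcal Y$. Its positive weights are
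\[
a_\ast+n_0+z+1,\ \dots,\ a_\ast+m\quad\text{and}\quad a_\ast+m+i(2c+1),\ 1\le i\le k .
\]
\item Let $\phi=\phi_0\otimes|\det|^c$, where $\phi_0$ on $\GL_{2k}$ is of CM type with positive weights $a_\ast+m+(i-\frac12)(2c+1)$, $1\le i\le k$.
\end{itemize}
In both applications of Theorem \ref{nonvan} we choose $\mathcal N$ as follows: at $\p\mid p$, no character in the cuspidal support of the new representation times one in that of a member of $\mathcal S$ equals $|\cdot|^{\pm1/2}$.

Let $\Pi_\alpha$ be induced from $\pi\otimes\alpha,\kappa,\rho$, and let $\Sigma_\beta$ be induced from $\pi'\otimes\beta,\eta,\tau,\phi$, arranged by decreasing real exponent. Their ranks are $M+1$ and $M$ for some $M$. Their weights $x_i$ and $y_j$ satisfy
\begin{equation}\label{interlace}
x_1>-y_M>x_2>\dots>-y_1>x_{M+1},\qquad x_i+y_j\in\tfrac12+\Z .
\end{equation}
A \emph{partial rank} is the sum of the ranks of a non-empty set of cuspidal constituents.

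\begin{Pro}\label{complete}
\begin{enumerate}[(i)]
\item No partial rank of $\Pi_\alpha$ is a partial rank of $\Sigma_\beta$.
\item At real places $\Pi_\alpha$ is irreducible and generic, and $\Sigma_\beta$ is a standard module. Their generic constituents are cohomological up to twist, and the local $L$-factor of the product is finite at $1/2$.
\item At finite places both are standard modules. They are irreducible after a generic unramified twist of $\pi$, resp.\ $\pi'$. At $\p\mid p$ their characters $\nu,\nu'$ satisfy the hypotheses of Proposition \ref{euler}.
\item There are functions $B_0,C_0$ without zeros on $\mathcal X$, resp.\ $\mathcal Y$, such that for all $\alpha,\beta$
\[
L^{p,\infty}(\tfrac12,\Pi_\alpha\times\Sigma_\beta)\prod_{\p\mid p}\prod_{i+j\le M+1}\gamma(\tfrac12,\nu_i\nu'_j,\psi_\p)^{-1}=A(\alpha\beta)B_0(\alpha)C_0(\beta),
\]
all factors being finite.
\end{enumerate}
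\end{Pro}
\begin{proof}
(i) This is clear if $n_0=0$. Otherwise put $n''=n-2n_0-1\le n-3$. The partial ranks of $\Sigma_\beta$ lie in $\{0,2m,2k,2m+2k\}+[0,n'']$, and $M=2m+2k+n''$. Those of $\Pi_\alpha$ are $M+1$, $r$ and $M+1-r$, with non-zero $r\in\{n,2z,n+2z\}$. We have $n''+3\le r<2m<2k$, and the claim follows.

(ii) Both representations are induced from discrete series of $\GL_2$ with nested pairs of weights, and at most two characters. With at most one character this is the generic irreducible cohomological representation of the given weight (see \cite{JLS}). Two characters occur only if $nn'$ is odd. The two criticality conditions then say that their ratio is $\sgn^{j+1}|\cdot|^j$ with $j\ge1$. So their induction contains the innermost discrete series. The $\Gamma_\C$-factors have positive arguments by \eqref{interlace}. The $\Gamma_\R$-factors are finite by criticality.

(iii) By \eqref{LRS}, passing to the Langlands order only exchanges segments whose exponents differ by less than $1$. Such segments are not linked. For the same reason there are no links among the constituents of $\Pi_\alpha$, or between $\eta$ and $\tau$. There are none with $\phi$, because $c$ is large.

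All constituents except $\rho$ are nearly ordinary, and their weights are $p$-parallel. The positive slopes of $\rho_\p$ are consecutive and have the same sum as the positive weights. So they are at least $a_\ast+n_0+z+1$, and exceed all slopes of $\pi$ and $\kappa$. The negative slopes behave symmetrically. The outer $l$ characters of $\Sigma_{\beta,\p}$ on each side come from $\tau$ and $\phi$, and are unramified.

(iv) Split the left side according to pairs of constituents. By \eqref{interlace}, $i+j\le M+1$ is equivalent to $x_i+y_j>0$. So the pair $(\pi\otimes\alpha,\pi'\otimes\beta)$ gives $A(\alpha\beta)$. Every other pair depends on at most one of $\alpha,\beta$. All the $L$-functions are entire by (i).

The factors $\gamma(\frac12,\nu_i\nu'_j)^{-1}$ and $L(\frac12,\nu_i\nu_j')$ are finite unless $\nu_i\nu'_j=|\cdot|^{-1/2}$. They are non-zero unless $\nu_i\nu'_j=|\cdot|^{1/2}$. Both equalities are excluded
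\begin{itemize}
\item for pairs involving $\phi$, by complex absolute values,
\item for $\kappa,\rho$ against $\pi'\otimes\beta,\eta$, since the slope of $\nu_i\nu_j'$ has absolute value at least $3/2$,
\item for $\kappa,\rho$ against $\tau$, and for $\pi\otimes\alpha$, $\alpha\in\mathcal X$, against $\tau,\eta$, by our choices.
\end{itemize}
For arbitrary $\alpha$, if $\nu_i$ comes from $\pi\otimes\alpha$ and $i+j\le M+1$, then $\nu_i\nu'_j$ has positive slope. This proves finiteness.

It remains to see that the complete $L$-values of the auxiliary pairs are non-zero on $\mathcal X\times\mathcal Y$. A non-central value is taken at a point $\ge1$ or $\le0$ in the unitary normalization. It is non-zero by \cite{Sh} and the functional equation. The central values involving $\tau$ or $\rho$ are non-zero by construction.

This leaves $L(\frac12,\kappa\times\pi'\otimes\beta)$ for unitary $\beta$ in case (a). It is a Hecke $L$-value of a CM field with a $p$-ordinary CM type. The weights of $\kappa$ are at least $3/2$ in absolute value. So the cyclotomic line through this character contains non-central critical points. The $p$-adic $L$-function of Katz (see \cite{Ka}, and \cite{HT,KS} for general conductor) is therefore non-zero on this line. Hence almost all cyclotomic twists of the central value are non-zero. Before choosing $\tau$, we replace $\kappa$ by a twist that works for all $\beta\in\mathcal Y$.
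\end{proof}

\section{Boundedness of the distribution}\label{global}
If necessary we replace $(\Pi_\alpha,\Sigma_\beta)$ by $(\Pi_\alpha\otimes|\det|^{1/2},\Sigma_\beta\otimes|\det|^{-1/2})$, so that the highest weights $\mu,\mu'$ of Section \ref{stab} are integral. This affects no zeta integral, and we suppress it. Let $\mathcal V$ and $\mathcal V'$ be the duals of the algebraic representations with these highest weights. By \eqref{interlace} and the branching law there is an $H$-invariant linear form $\ell\ne0$ on $\mathcal V\otimes\mathcal V'$.

Let $S$ be a finite set of finite places, prime to $p$, outside which all our data are unramified away from $p$. Tame levels are neat and maximal outside $S$. We write $U_r,V_r,Q_r,t,\mathbf U$ for the products over $\p\mid p$ of the objects of Section \ref{local}.

\subsection{Cohomology with partial supports}
Let $\Pi$ be one of $\Pi_\alpha,\Sigma_\beta$, let $N$ be its rank and $\mathcal D$ its set of partial ranks. Put
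\[
X(K)=\GL_N(F)\backslash\GL_N(\A)/K\,\mathrm{SO}(N)^d\,\R_{>0}.
\]
Every point is represented by $g=\diag(t_1,\dots,t_N)\omega$, with positive reals $t_j\gg t_{j+1}$ and $\omega$ in a compact set. The ratios $t_j/t_{j+1}$ are well defined up to bounded factors. We put
\[
\|g\|=t_1/t_N,\qquad \mathbf r(g)=\prod_{j\notin\mathcal D}t_j/t_{j+1}.
\]
Let $\HH^\ast_{\mathcal D}(X(K),\cdot)$ be cohomology with supports in the closed sets on which $\mathbf r$ is bounded. Hecke operators act on it. It is the cohomology of the Borel--Serre compactification relative to $\partial_{\mathcal D}$, the union of the closed faces of the maximal parabolic subgroups of types $(j,N-j)$, $j\notin\mathcal D$. In particular, it is computed by a finite cell complex.

A differential form has \emph{mixed growth} if, for each of its derivatives, there is $C$ such that this derivative is $O(\|g\|^C\mathbf r(g)^{-A})$ for all $A$.

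\begin{Lem}\label{derham}
The forms of mixed growth compute $\HH^\ast_{\mathcal D}$ with complex coefficients.
\end{Lem}
\begin{proof}
We argue as in \cite{Bo}. These forms give a complex of fine sheaves on the compactification. Near a corner use the coordinates $t_{j+1}/t_j$ and a Euclidean ball. The invariant and Euclidean metrics agree up to powers of these coordinates. At a point of $\partial_{\mathcal D}$, integration from $0$ along a coordinate with $j\notin\mathcal D$ is a contracting homotopy which preserves the bounds. At any other point, contraction to an interior point proves the usual Poincar\'e lemma. So the complex resolves the extension by zero of the local system from the complement of $\partial_{\mathcal D}$.
\end{proof}

\subsection{Eisenstein classes}
\begin{Pro}\label{eis}
Let $\mathfrak m$ be the maximal ideal attached to $\Pi$ in the spherical Hecke algebra outside $S$ and $p$. Let $\mathcal W$ be $\mathcal V$ or $\mathcal V'$, as appropriate.
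\begin{enumerate}[(i)]
\item The Eisenstein map $\Eis$ is holomorphic at $\Pi$. Its Whittaker coefficient is a non-zero constant times the product of the local Whittaker functionals. Its image has vanishing constant terms of types $j\notin\mathcal D$ and has mixed growth.
\item There is a quotient $\HH^j_\infty$ of $\HH^j(\mathfrak g,\mathrm{SO}(N)^d\R_{>0};\Pi_\infty\otimes\mathcal W)$, depending only on the archimedean data, such that $\Eis$ induces an isomorphism
\[
\HH^j_\infty\otimes\Pi_f^K\cong\HH^j_{\mathcal D}(X(K),\mathcal W)_{\mathfrak m}.
\]
\end{enumerate}
\end{Pro}
\begin{proof}
(i) The point of evaluation lies in the closed positive chamber. No two constituents $\sigma_i$ are twists of each other by a power of $|\det|$. So the quotients $L(s,\sigma_i\times\sigma_j^\vee)/L(s+1,\sigma_i\times\sigma_j^\vee)$ in the constant terms are holomorphic there, by \cite{Sh}. The normalized intertwining operators are holomorphic by \cite[I.10]{MW2}. The constant in the Whittaker coefficient is the inverse of a product of partial $L$-values $L(1,\sigma_i\times\sigma_j^\vee)$, $i<j$, which are finite and non-zero.

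A constant term of type $j$ can only be non-zero if $j$ is a partial rank. Mixed growth then follows from the approximation by constant terms \cite[Lemma I.2.10]{MW}.

(ii) By Franke's theorem \cite{Fr} for Levi subgroups, every eigensystem in the cohomology of a face of $\partial_{\mathcal D}$ is that of an isobaric sum with a partial rank outside $\mathcal D$. By \cite{JS} it differs from that of $\Pi$. The Mayer--Vietoris sequence therefore gives $\HH^j_{\mathcal D}(X(K),\mathcal W)_{\mathfrak m}=\HH^j(X(K),\mathcal W)_{\mathfrak m}$.

By \cite{Fr,FS} and \cite{JS}, the latter is the relative Lie algebra cohomology of the space spanned by the Laurent coefficients of our Eisenstein series at the given point. These series are holomorphic, and their constant terms determine the inducing section. So this space is $\Ind(\bigotimes\sigma_i\otimes\C[\mathfrak a])$, where $\mathfrak a$ is the Lie algebra of the split centre of the Levi subgroup modulo that of $\GL_N$.

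By \cite[III.3.3]{BW}, the module $\C[\mathfrak a]$ enters the cohomology through the factor $\HH^\ast(\mathfrak a,\C[\mathfrak a])=\C$. The map $\HH^\ast(\mathfrak a,\C)\to\HH^\ast(\mathfrak a,\C[\mathfrak a])$ is onto. This gives the claim.
\end{proof}

We use level $U_r$ and the character $\langle\nu\rangle$ at $p$. Let $\mathcal E^j(\Pi)$ be the part of $\HH^j_{\mathcal D}(\cdot)_{\mathfrak m}$ on which $\mathbf U$ has unit eigenvalues. By Lemma \ref{line},
\begin{equation}\label{eigen}
\mathcal E^j(\Pi)=\HH^j_\infty\otimes\Pi_S^{K_S}\otimes\C f .
\end{equation}
Its dimension does not change if $\alpha$ or $\beta$ is multiplied by a totally even finite order character of $\cG_p$. We omit $j$ if it is $d\lfloor N^2/4\rfloor$.

\subsection{Modular symbols}
Let $Y_r=H(F)\backslash H(\A)/K_H^pQ_r\,\mathrm{SO}(M)^d$, where $K^p_H$ is contained in both tame levels. It is an oriented manifold of dimension
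\[
dM(M+1)/2=d\lfloor(M+1)^2/4\rfloor+d\lfloor M^2/4\rfloor .
\]
It maps to the locally symmetric spaces of $G$ and $H$ of levels $V_r$ and $V_r'$, by $h\mapsto hu_p^{-1}$ and $h\mapsto h$.

\begin{Lem}\label{proper}
On $Y_r$ we have $\max(t_1,t_M^{-1})\ll(\mathbf r_G\,\mathbf r_H)^{C}$ for some $C$.
\end{Lem}
\begin{proof}
The coordinates on $G$ are obtained by sorting $t_1,\dots,t_M,1$. Let $\varrho_1,\dots,\varrho_M$ be their successive ratios. Then $t_j/t_{j+1}\ll\varrho_j\varrho_{j+1}$, $t_1^{-1}\ll\varrho_1$ and $t_M\ll\varrho_M$.

If $j<M$ is a partial rank of $\Sigma_\beta$, then so is $M-j$. By Proposition \ref{complete}(i), neither $j$ nor $j+1=M+1-(M-j)$ is a partial rank of $\Pi_\alpha$. Neither are $M$ and $1$. So all ratios $t_j/t_{j+1}$, as well as $t_1^{-1}$ and $t_M$, are $\ll\mathbf r_G\mathbf r_H$.
\end{proof}

Thus the cup product of the pull-backs of two classes with partial supports has compact support on $Y_r$. For classes $x,y$ of levels $U_r,U'_r$ we define
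\[
\langle x,y\rangle_r=\int_{Y_r}\ell\bigl(u^{-1}t^rx\cup t'^{\,r}y\bigr).
\]
Here $t,t'$ are normalized by the same powers of $p$ as in $\mathbf U,\mathbf U'$. The definition makes sense because $\langle\nu\rangle$ and $\langle\nu'\rangle$ are trivial on $Q_r$, by Lemma \ref{orbit}.

By Proposition \ref{complete}(ii) and \cite{Ja}, the archimedean zeta integrals are holomorphic at $1/2$. Together with $\ell$ they define a bilinear form $Z_\infty$ on the relative Lie algebra cohomology groups in our two degrees. Jin, Liu and Sun \cite[Section 1.6]{JLS} prove that this form is non-zero for every pair of generic irreducible cohomological representations satisfying \eqref{interlace}. So $Z_\infty\ne0$. Moreover, each sign character of the component group occurs at most once in the cohomology of $\Pi_{\alpha,\infty}$ in our degree.

\begin{Pro}[Interpolation property]\label{interpo}
There are functions $B,C$ without zeros on $\mathcal X$, resp.\ $\mathcal Y$, with the following property. Let $x\in\mathcal E(\Pi_\alpha)$ and $y\in\mathcal E(\Sigma_\beta)$ be given by $\omega\otimes v\otimes f$ and $\omega'\otimes v'\otimes f'$. Then for all large $r$
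\[
\langle x,y\rangle:=\langle\mathbf U^{-r}x,\mathbf U'^{-r}y\rangle_r=A(\alpha\beta)B(\alpha)C(\beta)\,Z_\infty(\omega,\omega')\,Z^\circ_S(v,v').
\]
\end{Pro}
\begin{proof}
By Lemma \ref{proper}, the product of two forms of mixed growth is rapidly decreasing on $Y_r$. By Lemma \ref{derham} and Stokes' theorem we may compute the pairing with the Eisenstein forms. By Lemma \ref{line} it is then $\vol(K_H^pQ_r)^{-1}$ times a finite sum of absolutely convergent integrals
\[
\int_{H(F)\backslash H(\A)}\varphi(h)\varphi'(h)|\det h|^{s-1/2}\,dh\Big|_{s=1/2},
\]
where the Eisenstein series $\varphi,\varphi'$ have components $u^{-1}f_r$ and $f'_r$ at $p$. These integrals are entire in $s$.

Ichino and Yamana \cite[Theorem 1.1]{IY} show that the regularization of such an integral equals the global Whittaker zeta integral. The regularization is the integral itself if the exponents of the products $\varphi_P\,\varphi'_{P\cap H}$ are negative for all proper parabolic subgroups $P$ of $G$ with $P\cap H$ standard \cite[Section 3]{IY}. A maximal such $P$ has type $j$ or $j+1$ if $P\cap H$ has type $j$. As in the proof of Lemma \ref{proper}, one of the two constant terms vanishes. So the condition is empty.

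The integral is therefore an Euler product. We insert Propositions \ref{eis}(i), \ref{euler} and \ref{complete}(iv). The factor $\vol(Q_r)$ cancels. Each remaining constant is non-zero and depends on only one of $\alpha,\beta$.
\end{proof}

\begin{Cor}[Rationality]\label{rational}
Let $\lambda,\lambda'$ be critical with $\lambda_\infty=\lambda'_\infty$ and $A(\lambda)A(\lambda')\ne0$. Then $A(\lambda')/A(\lambda)\in\Qb$.
\end{Cor}
\begin{proof}
Let $\delta=\lambda'/\lambda$, of order $e$. Take $\mathcal X=\{\delta^i\}$ and $\mathcal Y=\lambda\mathcal X$. By Proposition \ref{interpo} at $(1,\lambda)$, the form $Z_\infty$ factors through the quotients $\HH_\infty$. On $G$ fix a sign whose line pairs non-trivially under $Z_\infty$.

The Hecke eigenvalues are algebraic by \cite{Cl}. So the spaces \eqref{eigen}, in the limit over $K_S$, have a $\Qb$-structure for which $\langle\cdot,\cdot\rangle$ is algebraic. The standard modules $\Pi_S$ have the $\Qb$-structure given by algebraic-valued Whittaker functions, for which $Z_S^\circ$ is algebraic and non-zero. Their endomorphisms are scalars. Hence the first structure is the tensor product of the second with a $\Qb$-structure on $\HH_\infty$, which depends on $\alpha$, resp.\ $\beta$.

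Choose algebraic $\omega_\alpha,\omega'_\beta$ with $Z_\infty(\omega_\alpha,\omega'_\beta)\ne0$. As the $\omega_\alpha$ lie on one line, this number is a function of $\alpha$ times a function of $\beta$. So there are non-zero $b(\alpha),c(\beta)$ with $A(\alpha\beta)b(\alpha)c(\beta)\in\Qb$ on $\mathcal X\times\mathcal Y$.

Taking $\beta=\lambda\delta^{-i}$ gives $A(\lambda')/A(\lambda)\in\Qb^\ast\,b(\delta^i)/b(\delta^{i+1})$ for every $i$. The product over $i\bmod e$ shows that the $e$-th power of the ratio is algebraic.
\end{proof}

\subsection{Families of Eisenstein classes}
Write $\cG_p=\Delta\times\Gamma$ with $\Delta$ finite and $\Gamma$ torsion-free. Let $\bn$ be the finite order twist of $|\cdot|$ whose avatar is trivial on $\Delta$ and equals $\mathbf N$ on $\Gamma$. We identify Hecke characters with their avatars.

Fix a critical character $\lambda_0$ and take $\mathcal X=\{1\}$, $\mathcal Y=\{\lambda_0\}$. Let $\mathcal J$ be the finite set of integers $j$ such that $\lambda_0\bn^j$ is critical. From now on
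\[
\alpha\in\hG,\qquad\beta=\lambda_0\gamma\bn^j\quad(\gamma\in\hG,\ j\in\mathcal J).
\]

\begin{Pro}\label{family}
Let $x\in\mathcal E(\Pi_1)$ and $y\in\mathcal E(\Sigma_{\lambda_0})$. There are classes $x_\alpha\in\mathcal E(\Pi_\alpha)$ and $y_\beta\in\mathcal E(\Sigma_\beta)$ with $x_1=x$ and $y_{\lambda_0}=y$ such that the following holds. For all Hecke operators $h,h'$ at $S$ with coefficients in $\Lambda[1/p]$ there is $\cF\in R[[\Gamma\times\Gamma]][1/p]$ with
\[
\cF(\alpha,\gamma\bn^j)=\langle hx_\alpha,h'y_\beta\rangle .
\]
If $x$ lies in a sign eigenspace, we may choose all $x_\alpha$ with the same sign.
\end{Pro}
\begin{proof}
\emph{The families.} We use Hida's method \cite{Hi}. Choose a $G(\mathcal O_p)$-stable lattice $L\subset\mathcal V$ which is the sum of its weight spaces. The normalized $t$ acts on $L$ by non-negative powers of $p$. Let $L^0$ be the summand on which it is the identity. Modulo $p^r$, the module $L^0$ is a quotient of $L$ for $U_r$ and a submodule for $V_r$, and $t^r$ is the composite $L\to L^0\to L$. So $L/p^r\to L^0/p^r$ induces an isomorphism on $\mathbf U$-ordinary cohomology.

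Let $\Gamma_r$ be the quotient of $\Gamma$ by the image of $1+p^r\mathcal O_p$, and put $\Lambda_r=(R/p^r)[\Gamma_r]$. Let $g\in U_r$ act on $\Lambda_r$ by the inverse of $\langle\nu\rangle(g)\,[\prod_i g_{ii}]$. Here $\nu$ belongs to $\Pi_1$, and at each $\p$ the index $i$ runs over the positions of the characters of $\pi_\p$.

Let $\mathcal P_r$ be the ordinary part of the complex which computes $\HH^\ast_{\mathcal D}$ of level $U_r$ with coefficients $L^0\otimes\Lambda_r$. It is perfect over $\Lambda_r$. The Iwahori decomposition gives $U_rtU_{r+1}=U_{r+1}tU_{r+1}$. So $\mathbf U$ lowers the level, and $\mathcal P_{r+1}\otimes^L\Lambda_r\cong\mathcal P_r$. By \cite[Section 2]{KT} the $\mathcal P_r$ glue to a perfect complex $\mathcal P$ over $\Lambda$ with Hecke action. Its specialization at $\alpha$ computes the ordinary cohomology with coefficients $\mathcal V$ and the character of $\Pi_\alpha$.

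The Hecke eigenvalues of the $\Pi_\alpha$ are polynomials in the values of $\alpha$. So they come from one $\Lambda[1/p]$-valued eigensystem. By \eqref{eigen}, Lemma \ref{lift} applies and lifts $x$. Let $x_\alpha$ be the specializations of the lift. A sign projector gives the last assertion.

We argue in the same way on $H$. Let $L'_j$ be the lattice belonging to $\lambda_0\bn^j$. The line $L_j'^0$ is $L_0'^0$ twisted by the $(-j)$-th power of the norm of $\prod_ig_{ii}$, where $i$ now runs over the positions of $\pi'$. So the specialization of $\mathcal P'$ at $\gamma\bn^j$ computes the ordinary cohomology with the weight and character of $\Sigma_\beta$. This gives the $y_\beta$.

\emph{The invariant forms.} Let $\ell_j$ be the invariant form for the weight $j$. Restrict $\ell_j\circ(u^{-1},1)$ to $L^0\otimes L_j'^0\cong L^0$. We claim that these restrictions are non-zero and proportional.

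They are equivariant for the algebraic group $Q=\bar B_H\cap u^{-1}\bar Pu$, with a character independent of $j$ by Lemma \ref{orbit}. The open orbit of that lemma shows two things. First, $\ell_j\circ(u^{-1},1)$ is non-zero on the product of the lowest weight vectors. Second, $Q$ has a dense orbit through the base point of $\bar B\backslash\bar P$. So the $Q$-translates of the lowest weight vector span $L^0[1/p]$. This proves the claim. We scale the $\ell_j$ so that they are integral and have the same restriction. This changes $Z_\infty$ by non-zero constants.

\emph{The pairing.} After multiplication by a power of $p$, the two families with $h,h'$ applied have reductions $x_r,y_r$ with coefficients $L^0\otimes\Lambda_r$ and $L_0'^0\otimes\Lambda_r$. By Lemma \ref{orbit} the group $Q_r$ acts trivially on $\Lambda_r\otimes\Lambda_r$. The common restriction of the $\ell_j$ therefore defines
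\[
\cF_r=\langle\mathbf U^{-r}x_r,\mathbf U'^{-r}y_r\rangle_r\in\Lambda_r\otimes\Lambda_r .
\]
Fix $(\alpha,\beta)$. For large $r$, the value of $\cF_r$ at $(\alpha,\gamma\bn^j)$ is $\langle hx_\alpha,h'y_\beta\rangle$ modulo $p^r$, because $t^r$ factors through $L^0$ modulo $p^r$. Lift the $\cF_r$ to the compact ring $R[[\Gamma\times\Gamma]]$ and let $\cF$ be a limit point.
\end{proof}

\subsection{Proof of the Main Theorem}
Part (i) is Corollary \ref{rational}. For (ii) and (iii) we work on one component of the character space. If $A$ vanishes at all critical characters of this component, there is nothing to prove. Otherwise choose $\lambda_0$ on it with $A(\lambda_0)\ne0$, and put $A_j(\gamma)=A(\lambda_0\gamma\bn^j)$. It suffices to find $\mathcal A\in\breve R[[\Gamma]]$ and $c_j\in\C_p^\ast$ with
\begin{equation}\label{goal}
A_j(\gamma)=c_j\,\mathcal A(\gamma\bn^j)\qquad\forall\gamma\in\hG,\ j\in\mathcal J .
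\end{equation}

Take the tame levels small enough for Lemma \ref{tame}, and such that $Z_S^\circ\ne0$ on the invariants at $(1,\lambda_0)$. By Proposition \ref{interpo} there are $x\in\mathcal E(\Pi_1)$ in a sign eigenspace and $y\in\mathcal E(\Sigma_{\lambda_0})$ with $\langle x,y\rangle\ne0$. Extend them to families.

Then $x_\alpha=\omega\otimes v_\alpha\otimes f$ with a fixed $\omega$. Let $v'_\beta$ be the vector at $S$ obtained by contracting a representative of $y_\beta$ with $Z_\infty(\omega,\cdot)$. We have
\[
\langle hx_\alpha,h'y_\beta\rangle=A(\alpha\beta)B(\alpha)C(\beta)\,Z_S^\circ(hv_\alpha,h'v'_\beta).
\]
For $h=h'=1$ this is a non-zero element of $R[[\Gamma\times\Gamma]][1/p]$, by Proposition \ref{family}.

We view the variables $X,Y$ of Lemma \ref{tame} at a place of $S$ as its Frobenius element in $\Gamma$. This element has infinite order. So the products $D,D'$ over $S$ of the polynomials of that lemma are non-zero in $\Lambda[1/p]$. Hence there is a point $(\alpha_1,\beta_1)$ with $j=0$ at which $\langle x_{\alpha_1},y_{\beta_1}\rangle$, $D$ and $D'$ are all non-zero. Choose products $w,w'$ of local linear forms with $w(v_{\alpha_1})w'(v'_{\beta_1})\ne0$.

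Now apply Proposition \ref{family} to the operators of Lemma \ref{tame}, add the results and clear denominators. We get $\cF\in R[[\Gamma\times\Gamma]]$ and functions $B',C'_j$ with
\begin{equation}\label{shape}
\cF(\alpha,\gamma\bn^j)=A_j(\alpha\gamma)\,B'(\alpha)\,C'_j(\gamma).
\end{equation}
Here $B'(\alpha)=B(\alpha)D(\alpha)^ew(v_\alpha)$ does not depend on $j$. The element $\cF$ is non-zero, by the choice of $(\alpha_1,\beta_1)$.

Proposition \ref{factor} for $j=0$ gives $\cF=\mathcal A\mathcal B\mathcal C$ and $B'=c\,\mathcal B$ with $c\ne0$. Let $j\in\mathcal J$ and $\chi,\chi_1\in\hG$ with $\mathcal A(\chi_1\bn^j)\ne0$. Choose $\gamma$ such that $\mathcal B(\chi/\gamma)\mathcal B(\chi_1/\gamma)\mathcal C(\gamma\bn^j)\ne0$. Then \eqref{shape} gives
\[
c\,A_j(\chi)C'_j(\gamma)=\mathcal A(\chi\bn^j)\,\mathcal C(\gamma\bn^j),
\]
and the same equation holds for $\chi_1$. The latter shows that $A_j(\chi_1)C_j'(\gamma)\ne0$. Dividing the two equations, we obtain \eqref{goal} with $c_j=A_j(\chi_1)/\mathcal A(\chi_1\bn^j)$.

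There are finitely many components, so the resulting measures on $\cG_p$ are bounded. They are unique because finite order characters span the locally constant functions. \qed

\section{Examples}
We take $F=\Q$. Let $E,E'$ be elliptic curves without complex multiplication which have good ordinary or multiplicative reduction at $p$. By Newton and Thorne \cite{NT} their symmetric powers are cuspidal automorphic. They have weight zero and are nearly ordinary. So, for all $a>b\ge0$ with $a+b$ odd, we obtain a measure on $\Z_p^\ast$ which interpolates the central values
\[
L\bigl(\Sym^aE\otimes\Sym^bE'\otimes\chi,\tfrac{a+b+1}2\bigr).
\]
The case $b=0$ falls under (A) of the introduction, and the case $a=b+1$ under (B).

For an example without self-duality, let $\mathcal K$ be an imaginary quadratic field in which $p$ splits. Let $E/\mathcal K$ be a modular elliptic curve with ordinary reduction above $p$. Assume that it has no complex multiplication and is not geometrically isogenous to its conjugate. Let $\xi$ be a Hecke character of infinity type $z/\bar z$.

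The automorphic induction $\pi$ of $\pi_E\otimes\xi$ is a nearly ordinary cuspidal representation of $\GL_4(\A)$ with weights $\pm\frac32,\pm\frac12$. It is not a twist of its dual. Otherwise either $\xi^2$ would come from $\Q$, or $E$ would be a twist of its conjugate up to isogeny. So $\pi$ has trivial coefficients, as in \cite{AG}, but no Shalika model, and its only critical point is the centre. The Main Theorem provides its $p$-adic $L$-function.

\end{document}
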